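\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{assp*}{(P) Bounded density}
\newtheorem*{assi*}{(I) Parameter regimes}
\newtheorem*{gc*}{$\mathbf{(GC.}q\mathbf{)}$}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\BH}{\mathbf{H}}
\newcommand{\BN}{\mathbf{N}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\Bk}{\mathbf{k}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\DE}{\mathbb{E}}
\newcommand{\DM}{\mathbb{M}}
\newcommand{\DP}{\mathbb{P}}
\newcommand{\DR}{\mathbb{R}}
\newcommand{\DZ}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
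\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\GC}{\mathbf{(GC.}q\mathbf{)}}
\newcommand{\condP}{\mathbf{(P)}}
\newcommand{\condI}{\mathbf{(I)}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Charge localization in the Anderson--Hubbard chain]
{Charge localization in the ground state of the Anderson--Hubbard chain at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin-$\frac12$ electrons on $\DZ$ with an i.i.d.\ random potential and the Hubbard interaction, at fixed chemical potential. We prove that ground state correlations of charged observables, including the one-particle density matrix and the pair correlation, decay at a stretched exponential rate with high probability, uniformly in the volume. This holds for weak interaction at any disorder and any filling, for any repulsive interaction and any disorder at low density, and for strong disorder at any interaction and any filling. No gap, uniqueness or clustering property of the spin sector is needed.
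\end{abstract}
\maketitle

%---------------------------------------------------------------------%
\section{Introduction}\label{sec:intro}

A basic question about disordered electrons is whether an Anderson insulator survives the interaction when the density is positive. The standard model is the Anderson--Hubbard Hamiltonian
\begin{equation}\label{eq:H}
\BH=\sum_{x,y\in\Lambda}\sum_{\sigma=\uparrow,\downarrow}\bigl(-t\Delta+V-\mu\bigr)(x,y)\,c^*_{x\sigma}c_{y\sigma}+U\sum_{x\in\Lambda}n_{x\uparrow}n_{x\downarrow},
\end{equation}
acting in the fermionic Fock space over a finite interval $\Lambda\subset\DZ$. Here $\Delta$ is the lattice Laplacian, $V$ is a random potential, $t>0$ is the hopping amplitude, $\mu$ is the chemical potential and $U$ is the interaction strength. For $U=0$ the ground state correlation $\langle c^*_{x\sigma}c_{y\sigma}\rangle$ decays exponentially \cite{KS80,AG98}. Localization is predicted to persist for $U\ne0$ \cite{GS88}. To our knowledge this has not been proved for \eqref{eq:H} at positive density in any interacting regime.

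For a fixed number of particles, localization was established by Chulaevsky and Suhov \cite{CS09} and by Aizenman and Warzel \cite{AW09}, and at low energy by Ekanga \cite{E12}; see also \cite{FW15}. These bounds deteriorate as the particle number grows. Results uniform in the particle number are known for the random XXZ chain at bounded total energy \cite{EK24}.

At positive density, the closest results are the following. Mastropietro \cite{M17} proved decay of ground state correlations for spinless fermions in a quasi-periodic potential, with small hopping and small interaction. Seiringer and Warzel \cite{SW16} treated the disordered Tonks--Girardeau gas, which maps to free fermions. Matos and Schenker \cite{MS21} treated the disordered Hubbard model in the Hartree--Fock approximation. The works \cite{I16,DGHP24} concern strongly disordered spin chains whose unperturbed levels are non-degenerate, and the stability theorems \cite{BDDF22,HTW22} require local spectral gaps.

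The spin is an obstacle to all methods based on local non-degeneracy. The Hamiltonian \eqref{eq:H} is $SU(2)$ invariant, and a singly occupied localized orbital carries a moment that no potential can split. These moments are expected to form singlets on all length scales, with power-law correlations \cite{BL82}. One must therefore localize the charge in the presence of a spin sector about which essentially nothing is known.

In the present paper we do this in three regimes: weak interaction, low density and strong disorder. Theorem~\ref{thm:density} shows that the low density regime has positive, strictly increasing density. Theorem~\ref{thm:main} gives decay at rate $\exp(-|x-y|^\zeta)$ for charged correlations, for any prescribed $\zeta<1$, and Theorem~\ref{thm:mean} gives bounds in the mean. We do not reach $\zeta=1$. Higher dimensions, dynamics, and large $U$ at weak disorder and general filling are not covered.

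Our starting point is the idea behind \cite{E12}. A repulsive interaction can only raise the energy, and the remaining particles can never supply energy. Hence a one-particle estimate near the spectral edge controls a many-particle system, whatever the size of the interaction. We apply this to a region of the chain instead of a group of particles, and measure the energy of the rest of the system from its own ground state. The outcome is a local operator inequality that is independent of the particle number (Theorem~\ref{thm:low}). Inequalities of the same form hold in the other two regimes. They are all the information about $\BH$ that we use, apart from a Wegner-type bound and the size of the hopping terms.

The induction on the particle number in \cite{CS09,E12} is not available here. We replace it by a comparison of $\BH$ with a Markov generator on charge configurations, in which the spins and the fermionic signs have disappeared, followed by a Peierls argument in space-time. Several ingredients have precedents. The comparison operator resembles the sign-free effective Hamiltonian of \cite{tH95}, and its exponential tilts follow Davies \cite{D87}. The use of concavity in the random field goes back to \cite{AWe90}. Resetting a region to a reference state is used in \cite{BDDF22}, and cutting a chain along localized eigenfunctions in \cite{DHO20}. The role of rare weak links in one dimension was emphasized in \cite{AKPR04}.

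The model and the results are stated in Section~\ref{sec:model}. Section~\ref{sec:scheme} formulates a finite-size criterion, states the Wegner-type bound and verifies the criterion in the three regimes. Section~\ref{sec:spacetime} derives localization from the criterion. The main theorems are proved in Section~\ref{sec:proofs}. Two auxiliary proofs are given in the Appendix.

%---------------------------------------------------------------------%
\section{The model and the main results}\label{sec:model}

\subsection{Basic notations}

Intervals are understood as subsets of $\DZ$. The one-particle operator is
\[
(H^{(1)}f)(x)=(2t+V_x)f(x)-tf(x-1)-tf(x+1),
\]
and $H^{(1)}_Z$ is its restriction to $Z\subset\DZ$ with simple boundary conditions. For an operator $K$ on $\ell^2(\Lambda)$ put $\dG(K)=\sum_{x,y,\sigma}K(x,y)c^*_{x\sigma}c_{y\sigma}$. The map $\dG$ is monotone and $\|\dG(K)\|\le2\|K\|_1$, where $\|\cdot\|_1$ is the trace norm. For $Z\subset\Lambda$ set
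\[
\BH_Z=\dG\bigl(H^{(1)}_Z-\mu\mathbf 1_Z\bigr)+U\sum_{x\in Z}n_{x\uparrow}n_{x\downarrow},\qquad \BH=\BH_\Lambda,\qquad E_0=\min\spec\BH .
\]
A \emph{ground state} is any unit vector $\Omega$ of the Fock space with $\BH\Omega=E_0\Omega$. We write $n_x=n_{x\uparrow}+n_{x\downarrow}$, $\BN=\sum_xn_x$ and $\BN_{<x}=\sum_{y<x}n_y$. An operator $A$ \emph{acts in} $Z$ if it is a polynomial in the $c_{x\sigma},c^*_{x\sigma}$ with $x\in Z$. It has \emph{charge} $k$ if $[\BN,A]=kA$.

Number-conserving operators built from mutually orthogonal one-particle subspaces act on different tensor factors of the Fock space. If $\BH=\sum_j\BH_j+\BH'+\BR$, where the $\BH_j$ and $\BH'$ are self-adjoint operators of this kind, then $E_0\le\sum_j\min\spec\BH_j+\min\spec\BH'+\|\BR\|$. Consequently
\begin{equation}\label{eq:decouple}
\BH-E_0\ge\sum_j\bigl(\BH_j-\min\spec\BH_j\bigr)-2\|\BR\| .
\end{equation}

\subsection{Assumptions}

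\begin{assp*}
The random variables $V_x$, $x\in\DZ$, are i.i.d. Their distribution has support $[0,1]$ and a bounded density $\rho$.
\end{assp*}

With this normalization, large $t$ means weak disorder.

\begin{assi*}
One of the following holds.
\begin{enumerate}[\rm(i)]
\item \emph{Weak interaction:} $t>0$ and $\mu\in\DR$ are arbitrary, and $|U|\le U^*(t)$.
\item \emph{Low density:} $t>0$ and $U\ge0$ are arbitrary, and $\mu\le\mu^*(t)$.
\item \emph{Strong disorder:} $U,\mu\in\DR$ are arbitrary, and $0<t\le t^*$.
\end{enumerate}
\end{assi*}

The positive thresholds $U^*(t)$, $\mu^*(t)$, $t^*$ are provided by Theorem~\ref{thm:main}.

\subsection{Statement of the results}

Let $N_\Lambda(\mu)$ be the smallest particle number of a ground state. For $U\ge0$ we have $N_\Lambda(0)=0$.

\begin{theorem}[The density is positive and strictly increasing]\label{thm:density}
Assume $\condP$, $t>0$ and $U\ge0$. If $0\le\mu_1<\mu_2\le1$, then
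\[
\liminf_{|\Lambda|\to\infty}|\Lambda|^{-1}\,\DE\bigl[N_\Lambda(\mu_2)-N_\Lambda(\mu_1)\bigr]>0 .
\]
\end{theorem}

\begin{theorem}[Localization of the charge]\label{thm:main}
Assume $\condP$, and let $p>0$ and $0<\zeta<1$. There exist $U^*(t),\mu^*(t),t^*>0$ and $L^*(t)<\infty$, depending also on $p,\zeta,\rho$, such that the following holds under $\condI$. Let $L\ge L^*(t)$ be an integer and let $\Lambda$ be a finite interval containing $x$ and $x+L$. Then, with probability at least $1-L^{-p}$,
\begin{equation}\label{eq:main}
\bigl|\langle\Omega,AA'\Omega\rangle\bigr|\le\|A\|\,\|A'\|\,\ee^{-L^\zeta}
\end{equation}
for every ground state $\Omega$, every $A$ of non-zero charge acting in $\Lambda\cap[x-L/2,x+L/2]$, and every $A'$ acting in $\Lambda\cap(x+L,\infty)$.
\end{theorem}

\begin{theorem}[Bounds in the mean]\label{thm:mean}
Under the hypotheses of Theorem~\ref{thm:main} there is $C<\infty$ such that, for all $\Lambda$ and all $x\ne y$ in $\Lambda$,
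\[
\DE\Bigl[\sup_\Omega\Bigl(\bigl|\langle\Omega,c^*_{x\sigma}c_{y\sigma'}\Omega\rangle\bigr|+\bigl|\langle\Omega,c^*_{x\uparrow}c^*_{x\downarrow}c_{y\downarrow}c_{y\uparrow}\Omega\rangle\bigr|\Bigr)\Bigr]\le C|x-y|^{-p},
\]
where the supremum runs over all ground states. In particular, for $0\le s<p-1$, the sums over $y$ of these averages weighted by $|x-y|^s$ are bounded uniformly in $x$ and $\Lambda$.
\end{theorem}

The proofs of Theorems~\ref{thm:main} and \ref{thm:mean} are prepared in the next two sections.

%---------------------------------------------------------------------%
\section{The localization scheme}\label{sec:scheme}

\subsection{Cells and heights}

Given an integer $\ell\ge1$, the \emph{cells} are the intervals $C_j=[j\ell,(j+1)\ell)$, $j\in\DZ$. We put $\widehat C_j=C_{j-1}\cup C_j\cup C_{j+1}$.

\begin{definition}[height]
A \emph{height in} $C_j$ is a self-adjoint operator with integer spectrum of the form $\BN_{<j\ell}+X$, where $X$ acts in $C_j$ and commutes with $\BN$.
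\end{definition}

A height counts the charge to the left of a cut placed in the cell. For a finite family of commuting heights, let $\eta$ denote a joint eigenvalue and $P_\eta$ the corresponding projection. We identify a function $F$ of $\eta$ with the operator $\sum_\eta F(\eta)P_\eta$. For $\eta\ne\eta'$ and real $F$ define
\[
b(\eta,\eta')=\|P_\eta\BH P_{\eta'}\|,\qquad
\fe(F)=\max_\eta\sum_{\eta'\ne\eta}b(\eta,\eta')\bigl(\cosh(F(\eta)-F(\eta'))-1\bigr).
\]
Throughout, $\lambda=600$. For $0<q<1$, our finite-size criterion is the following ``good cell'' property.

\begin{gc*}
There are an integer $\ell$, numbers $\delta,\varepsilon,\kappa>0$ with $\lambda\varepsilon\le\delta$, and events $\CG_j$ with $\DP(\CG_j)\ge1-q$ that depend only on the potential in $\widehat C_j$. The index $j$ is called \emph{good} if $\CG_j$ occurs. For every $\Lambda$ and every set $J$ of good indices with $\widehat C_j\subset\Lambda$, there are commuting heights in cells contained in $\bigcup_{j\in J}\widehat C_j$, and functions $z_j,\varphi_j,u_j$ ($j\in J$) of their joint eigenvalue, with the following properties.
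\begin{enumerate}[\rm(G1)]
\item $b(\eta,\eta')\le\kappa$, and $b(\eta,\eta')=0$ unless $\eta$ and $\eta'$ differ in a single coordinate, by at most $2$.
\item $z_j$ is one of the heights in $C_j$ plus an integer, and $\varphi_j$ is an average of heights in $C_j$ plus the same integer. Moreover $|\varphi_j-z_j|\le u_j$, and $|z_{j+1}-z_j|\le u_j$ if $j+1\in J$.
\item For all $S\subset J$, \ $\BH-E_0\ge\delta\sum_{j\in S}u_j-\varepsilon|S|$.
\item For all $S\subset J$ and $|a_j|\le\lambda$, \ $\fe\bigl(\sum_{j\in S}a_ju_j\bigr)\le\varepsilon|S|$ and $\fe\bigl(\sum_{j\in S}a_j\varphi_j\bigr)\le\varepsilon|S|$.
\item For every $j\in J$ there is $d_j\in\DR$ with $\pm(\BN_{<j\ell}-z_j-d_j)\le\frac1{40}+\kappa(\BH-E_0)$.
\end{enumerate}
\end{gc*}

Thus $u_j$ measures the deviation from the preferred charge near $C_j$. By (G3) a deviation costs energy, and by (G4) deviations are created slowly. Nothing is required of the spins.

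\subsection{Eigenvalue concentration bounds}

The next bound says that all states of very low energy have nearly the same charge density. It holds for all values of the parameters.

\begin{theorem}\label{thm:Wegner}
Assume $\condP$. Let $X\subset\Lambda$ and $s>0$. With probability at least $1-20\|\rho\|_\infty|X|s$ there are real numbers $a_y$, $y\in X$, such that for all $I\subset X$
\[
\pm\sum_{y\in I}(n_y-a_y)\le\frac1{20}+\frac{|X|}{s}\,(\BH-E_0).
\]
\end{theorem}

\begin{proof}
See the Appendix (Section~\ref{sec:appendix}).
\end{proof}

\subsection{Initial scale estimates}

We verify $\GC$ in the three regimes. We begin with low density, where the positivity of the interaction is the essential input.

\begin{theorem}[low density]\label{thm:low}
Assume $\condP$, and let $t>0$ and $0<q<1$. There is $\mu^*>0$ such that $\GC$ holds for all $U\ge0$ and $\mu\le\mu^*$, with constants independent of $U$ and $\mu$.
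\end{theorem}

\begin{proof}
Let $R$ be a large integer and $\ell=R^5$. Divide each cell into blocks of $R$ consecutive sites. Call $j$ good if every block in $\widehat C_j$ contains a site with $V_y\ge\frac12$. This fails with probability at most $3R^4\,\DP\{V_0<\frac12\}^R$, which is below $q$ for large $R$. Put
\[
\gamma=\frac1{R(2+R/t)},\qquad\mu^*=\frac\gamma2 .
\]
Let $B$ be such a block and $y\in B$ a site with $V_y\ge\frac12$. For $x\in B$ we have $|f(x)|\le|f(y)|+\sum_{e\subset B}|\nabla_ef|$, where $e$ runs over bonds. The Cauchy--Schwarz inequality gives the one-particle bound
\begin{equation}\label{eq:block}
t\sum_{e\subset B}|\nabla_ef|^2+\sum_{x\in B}V_x|f(x)|^2\ge\gamma\sum_{x\in B}|f(x)|^2 .
\end{equation}

As heights we take all $\BN_{<x}$ with $x\in\bigcup_{j\in J}\widehat C_j$. Set $g_j(x)=\max\{0,1-\dist(x,C_j)/\ell\}$ and
\[
z_j=\BN_{<j\ell},\qquad\varphi_j=\frac1\ell\sum_{x\in C_j}\BN_{<x},\qquad u_j=\sum_xg_j(x)\,n_x .
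\]
The function $g_j$ vanishes at both endpoints of $\widehat C_j$, so $u_j$ is a function of the heights. A hop changes at most one height, by $1$, and $b\le2t$. So (G1), (G2) and (G5) hold with $\kappa=2t$. The functions in (G4) depend on at most $3\ell|S|$ heights and change by at most $3\lambda/\ell$ under a hop. Hence their value of $\fe$ is at most $12t\ell|S|(\cosh(3\lambda/\ell)-1)=O(R^{-5})|S|$.

It remains to prove (G3). For $Z\subset\Lambda$ write $\BH=\BH_Z+\BH_{\Lambda\setminus Z}+\mathbf T_Z$, where $\mathbf T_Z$ is the hopping between $Z$ and its complement. Use as a trial state the vacuum in $Z$ together with a ground state of $\BH_{\Lambda\setminus Z}$. This shows $\BH_{\Lambda\setminus Z}\ge E_0$. Since $U\ge0$, we obtain
\begin{equation}\label{eq:empty}
\BH-E_0\ge\dG\bigl(H^{(1)}_Z-\mu\mathbf 1_Z\bigr)+\mathbf T_Z ,
\end{equation}
and the right-hand side is a second quantized one-particle operator.

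Suppose first that $S$ lies in one residue class modulo $3$. Then $G=\bigcup_{j\in S}\widehat C_j$ is a disjoint union. Put $g=\sum_{j\in S}g_j$, and let $\bar g(e)$ be the larger of the two values of $g$ on the bond $e$. Integrating \eqref{eq:empty} with $Z=\{g>r\}$ over $r\in(0,1)$ gives $\BH-E_0\ge\dG(K)$, where
\[
\langle f,Kf\rangle=t\sum_e\bar g(e)|\nabla_ef|^2+\sum_xg(x)(V_x-\mu)|f(x)|^2-t\sum_x\sum_{e\ni x}\bigl(\bar g(e)-g(x)\bigr)|f(x)|^2 .
\]
The last sum involves only $x\in G$, and $\bar g(e)-g(x)\le1/\ell$. On the block containing $x$ we have $g\ge g(x)-R/\ell$. Put $a=1+2t$. Using \eqref{eq:block}, $\gamma R\le1$ and $\mu\le\gamma/2$, we get
\[
\langle f,Kf\rangle\ge\sum_{x\in G}\Bigl(\frac\gamma2g(x)-\frac a\ell\Bigr)|f(x)|^2 .
\]
The bracket is at least $\gamma g(x)/4$ unless $g(x)<4a/(\gamma\ell)$. For large $R$ this happens at no more than $10a/\gamma$ sites of each $\widehat C_j$. Since $n_x\le2$,
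\[
\BH-E_0\ge\frac\gamma4\sum_{j\in S}u_j-\frac{20a^2}{\gamma\ell}\,|S| .
\]
For general $S$, average the inequalities for its three residue classes. Thus (G3) and (G4) hold with $\delta=\gamma/12$, which is of order $R^{-2}$, and with $\varepsilon=O(R^{-3})$. For large $R$ we have $\lambda\varepsilon\le\delta$.
\end{proof}

In the other two regimes we take $\varphi_j=z_j$, and we use the following observation.

\begin{lemma}\label{lem:cut}
Suppose that commuting heights $h_i$ in $C_i$, $i\in J\cup(J+1)$, satisfy \emph{(G1)} with $b\le\varepsilon_1$. Let $m_j$ be integers, and set
\[
z_j=\varphi_j=h_j-\sum_{i\in J,\ i<j}m_i,\qquad u_j=|h_{j+1}-h_j-m_j| .
\]
Then \emph{(G2)} holds, and \emph{(G4)} holds with $\varepsilon=8\varepsilon_1\cosh(4\lambda)$.
\end{lemma}

\begin{proof}
(G2) is immediate. The functions in (G4) depend on at most $2|S|$ heights. Each height has at most four possible jumps, and a jump changes the function by at most $4\lambda$.
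\end{proof}

\begin{theorem}[strong disorder]\label{thm:strong}
Assume $\condP$, and let $0<q<1$. There is $t^*>0$ such that $\GC$ holds for all $0<t\le t^*$ and $U,\mu\in\DR$, with constants independent of these parameters.
\end{theorem}

\begin{proof}
Take $\ell=1$ and $h_j=\BN_{<j}$. Then (G1) holds with $b\le\varepsilon_1=2t^*$, and (G5) is trivial. The operator $\BH_{\{j\}}$ equals $0$, $2t+V_j-\mu$ and $2(2t+V_j-\mu)+U$ on states with $n_j=0,1,2$ respectively. Call $j$ good if these three numbers are at mutual distance at least $2\delta$. This fails with probability at most $12\|\rho\|_\infty\delta$, and we fix $\delta$ so that this is at most $q$.

Let $m_j$ be the minimizing occupation number. Then $\BH_{\{j\}}-\min\spec\BH_{\{j\}}\ge\delta|n_j-m_j|=\delta u_j$. The hopping terms that touch $S$ have total norm at most $4t|S|$. So \eqref{eq:decouple} gives (G3) with error $4\varepsilon_1|S|$. By Lemma~\ref{lem:cut}, it suffices to choose $t^*$ with $8\lambda\varepsilon_1\cosh(4\lambda)\le\delta$.
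\end{proof}

Note that a good site may be singly occupied, in which case it carries a free spin.

For weak interaction we recall two one-particle results, valid under $\condP$ for every $t>0$. Let $D$ be a finite interval and $\{f_\alpha\}$ an orthonormal eigenbasis of $H^{(1)}_D$. The Kunz--Souillard bound (\cite{KS80}; see \cite[Chapter 12]{AW15}) states that there are $C_0,c_0>0$, independent of $D$, with
\begin{equation}\label{eq:KS}
\DE\sum_\alpha|f_\alpha(x)f_\alpha(y)|\le C_0\,\ee^{-c_0|x-y|},\qquad x,y\in D .
\end{equation}
Wegner's estimate \cite[Chapter 4]{AW15} states that
\begin{equation}\label{eq:W1}
\DP\bigl\{\dist(\mu,\spec H^{(1)}_D)<r\bigr\}\le2r\|\rho\|_\infty|D| .
\end{equation}

\begin{theorem}[weak interaction]\label{thm:weak}
Assume $\condP$, and let $t>0$ and $0<q<1$. There is $U^*>0$ such that $\GC$ holds for all $|U|\le U^*$ and $\mu\in\DR$, with constants independent of $U$ and $\mu$.
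\end{theorem}

\begin{proof}
Let $\ell$ be large and even. Let $D_j=[l_j,r_j]$ be the left half of $C_j$, and let $\{f_\alpha\}$ be an eigenbasis of $H^{(1)}_{D_j}$. Put $Q_j=\sum_\alpha|f_\alpha(l_j)f_\alpha(r_j)|$. Call $j$ \emph{regular} if
\[
Q_j,\,Q_{j+1}\le\ee^{-c_0\ell/4}\qquad\text{and}\qquad\dist\bigl(\mu,\spec H^{(1)}_{C_j\cup C_{j+1}}\bigr)\ge2\ell^{-2}.
\]
Call $j$ good if $j-1$ and $j$ are regular. By \eqref{eq:KS} and \eqref{eq:W1}, this has probability at least $1-q$ for large $\ell$, uniformly in $\mu$.

\emph{The heights.} Let $\Pi^0_j$ be the projection onto the span of those $f_\alpha$ with $|f_\alpha(l_j)|\ge|f_\alpha(r_j)|$. Put $\Pi_j=\mathbf 1_{\{x<l_j\}}+\Pi_j^0$ and $h_j=\dG(\Pi_j)$. The projections $\Pi_j$ increase with $j$, so the $h_j$ are commuting heights. By construction,
\[
\|(1-\Pi_j)\mathbf 1_{\{l_j\}}\|^2\le Q_j,\qquad\|\Pi_j\mathbf 1_{\{r_j\}}\|^2\le Q_j .
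\]
The projection $\Pi_j$ commutes with $H^{(1)}_\Lambda$ except for the two bonds leaving $D_j$. Each of these contributes to $(1-\Pi_j)H^{(1)}_\Lambda\Pi_j$ a rank one operator of norm at most $t\sqrt{Q_j}$. So, for all indices that occur below,
\begin{equation}\label{eq:beta}
\|(1-\Pi_j)H^{(1)}_\Lambda\Pi_j\|_1\le\beta:=2t\,\ee^{-c_0\ell/8}.
\end{equation}
These two bonds, and the interaction terms in $D_j$, commute with all heights other than $h_j$. They change $h_j$ by at most $2$. Hence (G1) holds with $b\le\varepsilon_1:=4\beta+\ell U^*$.

\emph{The local gap.} Let $j$ be regular and $K_j=\Pi_{j+1}-\Pi_j$. The range of $K_j$ is contained in $\ell^2(C_j\cup C_{j+1})$, and $\|(1-K_j)H^{(1)}_\Lambda K_j\|_1\le2\beta$ by \eqref{eq:beta}. Therefore every eigenvalue of the compression of $H^{(1)}_\Lambda$ to this range lies within $2\beta$ of $\spec H^{(1)}_{C_j\cup C_{j+1}}$. For large $\ell$ it is thus at distance at least $\delta:=\ell^{-2}$ from $\mu$.

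Put $\BH_j=\dG(K_j(H^{(1)}_\Lambda-\mu)K_j)$. On the Fock space over the range of $K_j$, this operator has a unique ground state. Let $\mathbf P_j$ be the projection onto it and $m_j$ its particle number. Every particle or hole excitation costs at least $\delta$, and $\dG(K_j)=h_{j+1}-h_j$. With $u_j=|h_{j+1}-h_j-m_j|$ we thus have
\begin{equation}\label{eq:gap}
\BH_j-\min\spec\BH_j\ge\delta u_j,\qquad\BH_j-\min\spec\BH_j\ge\delta(1-\mathbf P_j).
\end{equation}

Let $S$ be a set of regular indices. We apply \eqref{eq:decouple} to the ranges of the $K_j$, $j\in S$, and their orthogonal complement. The remainder $\BR$ consists of two parts. The first is the second quantization of the block off-diagonal part of $H^{(1)}_\Lambda$, which has trace norm at most $4\beta|S|$. The second is the interaction in $\bigcup_{j\in S}(C_j\cup C_{j+1})$. So $\|\BR\|\le2\varepsilon_1|S|$, and
\begin{equation}\label{eq:sum}
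\BH-E_0\ge\sum_{j\in S}\bigl(\BH_j-\min\spec\BH_j\bigr)-4\varepsilon_1|S| .
\end{equation}
With \eqref{eq:gap} and Lemma~\ref{lem:cut}, this gives (G2)--(G4) with $\varepsilon=8\varepsilon_1\cosh(4\lambda)$.

\emph{Property} (G5). We have $h_j-\BN_{<j\ell}=X:=\dG(\Pi^0_j)$, with $0\le X\le\ell$ and $\Pi_j^0\le K_{j-1}$. Hence $\mathbf P_{j-1}X\mathbf P_{j-1}=d\,\mathbf P_{j-1}$ for some $d\in[0,\ell]$. By the Cauchy--Schwarz inequality, \eqref{eq:gap}, and \eqref{eq:sum} with $S=\{j-1\}$,
\[
\pm(X-d)\le\frac1{80}+81\ell^2(1-\mathbf P_{j-1})\le\frac1{80}+81\ell^4(\BH-E_0+4\varepsilon_1).
\]
Choose first $\ell$ large and then $U^*$ small, so that $324\,\ell^4\varepsilon_1\le\frac1{80}$ and $\lambda\varepsilon\le\delta$. Then $\GC$ holds with $\kappa=81\ell^4$.
\end{proof}

%---------------------------------------------------------------------%
\section{Space-time analysis}\label{sec:spacetime}

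In this section $p$ and $\zeta$ are fixed, and $q\in(0,\frac1{20}]$ is chosen so that
\begin{equation}\label{eq:q}
2(p+7)\,|\ln(1-2q)|\le\tfrac12(1-\zeta).
\end{equation}
We assume $\condP$ and $\GC$. For $L$, $x$ and $\Lambda$ as in Theorem~\ref{thm:main}, put
\[
w=\lceil(p+7)\ln L\rceil,\qquad T=\lceil L^{p+5}\rceil,\qquad M=\lceil L^\zeta\rceil,\qquad\tau=\lambda/\delta .
\]
Note that $\tau\varepsilon\le1$. We always take $L$ large, depending only on $p,\zeta,\rho$ and the constants in $\GC$.

\subsection{Walls}

\begin{definition}[wall]
A \emph{wall} is a set $\{j_0-w-1,\dots,j_0+w+1\}$ of good indices, and $j_0$ is its \emph{center}. The wall is \emph{inner} if all its sets $\widehat C_j$ lie in $(x+L/2,x+L]$. It is \emph{outer} if they all lie in $[x-L,x-L/2)$.
\end{definition}

\begin{lemma}\label{lem:walls}
With probability at least $1-L^{-p}$, there are $M$ disjoint inner walls and $M$ disjoint outer walls, and the conclusion of Theorem~\ref{thm:Wegner} holds for $X=\Lambda\cap[x-L,x+L]$ and $s=L^{-p-2}$.
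\end{lemma}

\begin{proof}
The event $\CG_j$ is independent of the family $\{\CG_i:|i-j|\ge3\}$, and $q\le2q(1-2q)^4$. By the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} and \eqref{eq:q}, a given set of $2w+3$ consecutive indices is a wall with probability at least
\[
(1-2q)^{2w+3}\ge\tfrac12L^{-(1-\zeta)/2}.
\]
Each of the two regions contains at least $cL/\ln L$ candidates that involve disjoint sets of cells, and these are independent. The expected number of walls among them is at least $\frac c2L^{(1+\zeta)/2}/\ln L$. By Chernoff's bound, fewer than $M$ occur with probability at most $\ee^{-L^\zeta}$. The conclusion of Theorem~\ref{thm:Wegner} fails with probability $O(L^{-p-1})$.
\end{proof}

From now on the potential is fixed in this event. Let $J$ be the union of $M$ disjoint inner walls and $M$ disjoint outer walls. If $x-L\notin\Lambda$ we use no outer walls; the left end of $\Lambda$ will play their role. We take the heights and functions provided by $\GC$ for this set $J$.

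\subsection{The comparison operator}

Let $\Omega$ be a ground state. Put $\psi(\eta)=\|P_\eta\Omega\|$ and $\CX=\{\eta:\psi(\eta)>0\}$. Thus $\psi$ is a unit vector in $\ell^2(\CX)$. On this space define
\[
(\CL g)(\eta)=\sum_{\eta'\in\CX\setminus\{\eta\}}b(\eta,\eta')\Bigl(\frac{\psi(\eta')}{\psi(\eta)}\,g(\eta)-g(\eta')\Bigr).
\]
This is a real symmetric matrix with non-positive off-diagonal entries, and $\CL\psi=0$. In particular $\ee^{-\tau\CL}$ has non-negative entries.

\begin{lemma}\label{lem:comparison}
Let $F$ be a real function of $\eta$.
\begin{enumerate}[\rm(A)]
\item If $\BH-E_0\ge F$, then $\CL\ge F$. In particular $\CL\ge0$.
\item $\|\ee^F\ee^{-\tau\CL}\ee^{-F}\|\le\ee^{\tau\fe(F)}$.
\item If $F\le\tau(\BH-E_0)+a$ with $a\in\DR$, then $\|\ee^{-\tau\CL}\ee^F\|\le\ee^{a+\tau\fe(F)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(A) Let $f$ be a real function of $\eta$. Since $(\BH-E_0)\Omega=0$,
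\begin{align*}
\langle f\Omega,(\BH-E_0)f\Omega\rangle&=-\frac12\sum_{\eta,\eta'}\bigl(f(\eta)-f(\eta')\bigr)^2\langle P_\eta\Omega,\BH P_{\eta'}\Omega\rangle\\
&\le\frac12\sum_{\eta\ne\eta'}\bigl(f(\eta)-f(\eta')\bigr)^2\,b(\eta,\eta')\psi(\eta)\psi(\eta')=\langle f\psi,\CL f\psi\rangle .
\end{align*}
Also $\langle f\Omega,Ff\Omega\rangle=\langle f\psi,Ff\psi\rangle$, and every real vector in $\ell^2(\CX)$ has the form $f\psi$.

(B) The symmetric part of $\ee^F\CL\ee^{-F}-\CL$ has entries $-b(\eta,\eta')(\cosh(F(\eta)-F(\eta'))-1)$. By Schur's test its norm is at most $\fe(F)$. Therefore
\begin{equation}\label{eq:tilt}
\operatorname{Re}\,\ee^{rF}\CL\ee^{-rF}\ge\CL-\fe(F),\qquad0\le r\le1 .
\end{equation}
Taking $r=1$ and using $\CL\ge0$ gives (B).

(C) Let $g_r=\ee^{rF}\ee^{-r\tau\CL}g$. By \eqref{eq:tilt} and (A),
\[
\frac12\frac{d}{dr}\|g_r\|^2\le\bigl\langle g_r,(F-\tau\CL+\tau\fe(F))g_r\bigr\rangle\le\bigl(a+\tau\fe(F)\bigr)\|g_r\|^2 .
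\]
Integrate over $0\le r\le1$ and take adjoints.
\end{proof}

\subsection{The path measure}

Let $A$ and $A'$ be as in Theorem~\ref{thm:main}, and let $k\in\DZ\setminus\{0\}$ be the charge of $A$. Then $A'$ commutes with all our heights. The operator $A$ commutes with the heights of the outer walls, and $[h,A]=kA$ for each height $h$ of an inner wall. Let $\Bk$ be the vector with entries $k$ at inner heights and $0$ at outer heights. Then $AA'P_\eta=P_{\eta+\Bk}AA'P_\eta$, so
\begin{equation}\label{eq:affinity}
|\langle\Omega,AA'\Omega\rangle|\le\|A\|\,\|A'\|\,\langle\psi,\Sigma\psi\rangle,
\end{equation}
where $\Sigma(\eta,\eta')=1$ if $\eta'=\eta+\Bk$, and $\Sigma(\eta,\eta')=0$ otherwise. Clearly $\|\Sigma\|\le1$.

Put $K_1=\Sigma\,\ee^{-\tau\CL}$, and $K_m=\ee^{-\tau\CL}$ for $m\ne1$. Define a positive measure $\DM$ on paths $(\eta_m)_{-2T-1\le m\le2T}$ in $\CX$ by the weights
\[
\psi(\eta_{-2T-1})\prod_{m=-2T}^{2T}K_m(\eta_{m-1},\eta_m)\;\psi(\eta_{2T}).
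\]
We write $\DM[\,\cdot\,]$ for integrals. Since $\ee^{-\tau\CL}\psi=\psi$, the total mass of $\DM$ is $\langle\psi,\Sigma\psi\rangle$. If the weight is multiplied by factors that depend on consecutive pairs $(\eta_{m-1},\eta_m)$, the integral is at most the product of the norms of the modified kernels. We use this repeatedly.

Along a path, the inner heights are forced to jump by $k$ between times $0$ and $1$. We subtract this jump. For $j\in J$ and $|m|\le2T$, set
\[
Z(j,m)=z_j(\eta_m)-k_{j,m},\qquad\Phi(j,m)=\varphi_j(\eta_m)-k_{j,m},
\]
where $k_{j,m}=k$ if $j$ belongs to an inner wall and $m\ge1$, and $k_{j,m}=0$ otherwise. Each wall $W$ defines a rectangle $W\times[-2T,2T]\subset\DZ^2$. For a nearest-neighbor edge $e$ of such a rectangle, $|\nabla_eZ|$ is the absolute difference of $Z$ at its endpoints.

\begin{lemma}\label{lem:moment}
For every set $\CA$ of edges of these rectangles,
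\[
\DM\Bigl[\exp\Bigl(100\sum_{e\in\CA}|\nabla_eZ|\Bigr)\Bigr]\le\ee^{3|\CA|}.
\]
\end{lemma}

\begin{proof}
We use (G2). For the horizontal edge from $(j,m)$ to $(j+1,m)$ it gives $|\nabla_eZ|\le u_j(\eta_m)$. For the vertical edge from $(j,m-1)$ to $(j,m)$ it gives $|\nabla_eZ|\le|\nabla_e\Phi|+u_j(\eta_{m-1})+u_j(\eta_m)$. Let $\mathcal V$ be the set of endpoints of the edges in $\CA$, so that $|\mathcal V|\le2|\CA|$, and let $\CA'$ be the set of vertical edges in $\CA$. Then
\[
\sum_{e\in\CA}|\nabla_eZ|\le3\sum_{(j,m)\in\mathcal V}u_j(\eta_m)+\sum_{e\in\CA'}|\nabla_e\Phi| .
\]
By the Cauchy--Schwarz inequality, it suffices to prove
\begin{equation}\label{eq:two}
\DM\Bigl[\exp\Bigl(\lambda\sum_{(j,m)\in\mathcal V}u_j(\eta_m)\Bigr)\Bigr]\le\ee^{4|\CA|},\qquad
\DM\Bigl[\exp\Bigl(200\sum_{e\in\CA'}|\nabla_e\Phi|\Bigr)\Bigr]\le(2\ee)^{|\CA|}.
\end{equation}

For the first bound, let $S_m=\{j:(j,m)\in\mathcal V\}$ and $F_m=\lambda\sum_{j\in S_m}u_j$. By (G3), $F_m\le\tau(\BH-E_0)+|S_m|$. By (G4), $\tau\fe(F_m)\le|S_m|$. Lemma~\ref{lem:comparison}(C) gives $\|K_m\ee^{F_m}\|\le\ee^{2|S_m|}$, and we multiply over $m$.

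For the second bound, use $\ee^{|y|}\le\ee^y+\ee^{-y}$ on each edge. This produces at most $2^{|\CA|}$ terms. Fix one of them. Let $S'_m$ be the set of $j$ for which the edge from $(j,m-1)$ to $(j,m)$ lies in $\CA'$. The kernel $K_m$ is then replaced by $\ee^{-F}\ee^{-\tau\CL}\ee^F$ for $m\ne1$, where $F=\sum_{j\in S_m'}\pm200\,\varphi_j$. For $m=1$ it is replaced by $\Sigma\,\ee^{-F}\ee^{-\tau\CL}\ee^F$, because $\varphi_j(\eta+\Bk)=\varphi_j(\eta)+k_{j,1}$. By (G4) and Lemma~\ref{lem:comparison}(B), these kernels have norm at most $\ee^{|S_m'|}$. This proves \eqref{eq:two}.
\end{proof}

\subsection{Broken and rough walls}

Two edges are \emph{adjacent} if they belong to a common unit square. Each edge has six neighbors, so at most $(6\ee)^r\le17^r$ connected sets of $r$ edges contain a given edge. An edge is \emph{bad} if $|\nabla_eZ|\ge1$. A \emph{cluster} is a connected component of the set of bad edges of one rectangle. The \emph{axis} of a wall with center $j_0$ is the segment $\{j_0\}\times[-T+1,T]$.

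\begin{definition}[broken, rough]
Given a path and a wall, let $\CK$ be the union of the clusters that contain an edge of the axis. The wall is \emph{broken} if one of these clusters has at least $w$ edges. It is \emph{rough} if $\sum_{e\in\CK}|\nabla_eZ|\ge T/4$.
\end{definition}

For a function $f$ of $m$, put
\[
\langle f\rangle_+=\frac1T\sum_{m=1}^Tf(m),\qquad\langle f\rangle_-=\frac1T\sum_{m=-T+1}^0f(m).
\]

\begin{lemma}\label{lem:geometry}
If a wall with center $j_0$ is neither broken nor rough, then
\[
\bigl|\langle Z(j_0,\cdot)\rangle_+-\langle Z(j_0,\cdot)\rangle_-\bigr|<\tfrac14 .
\]
\end{lemma}

\begin{proof}
See the Appendix (Section~\ref{sec:appendix}).
\end{proof}

\begin{lemma}\label{lem:Peierls}
The set of paths on which $M$ given walls are all broken has $\DM$-measure at most $(4L^{-2})^M$. The set of paths on which a given wall is rough has $\DM$-measure at most $\ee^{-T}$.
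\end{lemma}

\begin{proof}
A broken wall has a connected set of exactly $w$ bad edges that contains an edge of its axis. There are at most $2T\cdot17^w$ candidates for each wall. By Lemma~\ref{lem:moment} and Markov's inequality, $Mw$ given edges are all bad on a set of measure at most $\ee^{-97Mw}$. So the first measure is at most $(2T\ee^{-w})^M\le(4L^{-2})^M$.

If the wall is rough, then $\sum_{e\in\CK}|\nabla_eZ|\ge\frac12(|\CK|+T/4)$. For a prescribed set $\CK$, Lemma~\ref{lem:moment} bounds the measure of this event by $\ee^{-47|\CK|-12T}$. Each component of $\CK$ contains one of the fewer than $2T$ edges of the axis. Summing over $\CK$ gives at most
\[
\ee^{-12T}\Bigl(1+\sum_{r\ge1}17^r\ee^{-47r}\Bigr)^{2T}\le\ee^{-T}.\qedhere
\]
\end{proof}

\subsection{The charge between two walls}

Let $j$ be the center of an inner wall and $j'$ the center of an outer wall, and put $D=z_j-z_{j'}$. If there are no outer walls, put $D=z_j$. We call $D$ a \emph{trapped charge}. There are at most $M^2$ of them.

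\begin{lemma}\label{lem:trapped}
For each trapped charge $D$,
\[
\DM\bigl\{|\langle D(\eta_\cdot)\rangle_+-\langle D(\eta_\cdot)\rangle_-|\ge\tfrac12\bigr\}\le4\,\ee^{-\tau L^2/32}.
\]
\end{lemma}

\begin{proof}
The operator $\BN_{<j\ell}-\BN_{<j'\ell}$ is a sum of $n_y$ over a subset of $X=\Lambda\cap[x-L,x+L]$. If there are no outer walls, the same is true of $\BN_{<j\ell}$. By Lemma~\ref{lem:walls} and (G5), there is $d\in\DR$ with
\[
\pm(D-d)\le\tfrac1{10}+\bigl(2\kappa+3L^{p+3}\bigr)(\BH-E_0)\le\tfrac1{10}+4L^{p+3}(\BH-E_0).
\]
Put $\theta=\tau/(4L^{p+3})$ and $F=\pm\theta(D-d)$. Then $F\le\tau(\BH-E_0)+\theta/10$. By (G1), $\fe(F)\le8\kappa(\cosh2\theta-1)$, so $\tau\fe(F)\le\theta/40$ for large $L$. Lemma~\ref{lem:comparison}(C) gives $\|K_m\ee^F\|\le\ee^{\theta/8}$.

Insert $\ee^F$ at the times $1,\dots,T$, or at the times $-T+1,\dots,0$. By Markov's inequality, each of the four events
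\[
\pm\langle D(\eta_\cdot)-d\rangle_+\ge\tfrac14,\qquad\pm\langle D(\eta_\cdot)-d\rangle_-\ge\tfrac14
\]
has measure at most $\ee^{-\theta T/8}\le\ee^{-\tau L^2/32}$. Outside these events the two averages differ by less than $\frac12$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:criterion}
Assume $\condP$ and $\GC$, where $q\le\frac1{20}$ satisfies \eqref{eq:q}. Then the conclusion of Theorem~\ref{thm:main} holds for all $L\ge L^*$, where $L^*$ depends only on $p,\zeta,\rho$ and the constants in $\GC$.
\end{theorem}

\begin{proof}
Fix the potential in the event of Lemma~\ref{lem:walls}, and let $\Omega,A,A'$ be given. Consider a path on which no wall is rough, some inner wall is unbroken, and some outer wall is unbroken (if outer walls are used). Let $D$ be the corresponding trapped charge. Recall that $Z$ differs from $z$ only by the subtraction of $k$ on inner walls at positive times. Hence Lemma~\ref{lem:geometry} gives
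\[
\bigl|\langle D(\eta_\cdot)\rangle_+-\langle D(\eta_\cdot)\rangle_--k\bigr|<\tfrac12 .
\]
Since $|k|\ge1$, the path lies in the event of Lemma~\ref{lem:trapped}.

Every path therefore lies in one of the events estimated in Lemmas~\ref{lem:Peierls} and \ref{lem:trapped}. For large $L$, the total mass of $\DM$ satisfies
\[
\langle\psi,\Sigma\psi\rangle\le2(4L^{-2})^M+2M\ee^{-T}+4M^2\ee^{-\tau L^2/32}\le\ee^{-L^\zeta}.
\]
Now \eqref{eq:main} follows from \eqref{eq:affinity}. The event of Lemma~\ref{lem:walls} does not depend on $\Omega$, $A$ or $A'$.
\end{proof}

\begin{remark}
The dimension matters in two places. Walls of width of order $\ln L$ exist only because a separating set has bounded size. Moreover, Theorem~\ref{thm:Wegner} controls the physical charge, and in the proof of Lemma~\ref{lem:trapped} this is compared with the heights at just two points.
\end{remark}

%---------------------------------------------------------------------%
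\section{Proof of the results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:density}}

Put $g=(\mu_2-\mu_1)/2$ and $\mu'=\mu_1+g$. For $Z\subset\Lambda$, let $E_Z(\mu)=\min\spec\BH_Z$ and
\[
\Theta(Z)=2E_Z(\mu')-E_Z(\mu_1)-E_Z(\mu_2).
\]
By concavity, $\Theta(Z)\ge0$. Using ground states at $\mu_1$ and $\mu_2$ as trial states at $\mu'$, we get
\begin{equation}\label{eq:Theta}
\Theta(\Lambda)\le g\bigl(N_\Lambda(\mu_2)-N_\Lambda(\mu_1)\bigr).
\end{equation}

Call an interval $Q$ of $r$ sites \emph{special} if $V_y\in[\mu',\mu'+g/2]$ for all $y\in Q$. Since $U\ge0$, we then have $E_Q(\mu_1)=E_Q(\mu')=0$. For large $r$, at least $cr$ eigenvalues of $-t\Delta$ on $Q$ are below $g/4$, where $c=c(t,g)>0$. Fill the corresponding orbitals with spin-up electrons, which do not interact. This gives $E_Q(\mu_2)\le-crg/4$. Fix $r$ so large that $\Theta(Q)\ge16t+1$ for every special $Q$.

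Take $\lfloor|\Lambda|/r\rfloor$ disjoint intervals of $r$ sites in $\Lambda$, and remove the bonds at the ends of the special ones. Each special interval then changes the ground state energy by at most $4t$, and hence changes $\Theta$ by at most $16t$. After the removal, $\Theta$ is additive over the pieces. So $\Theta(\Lambda)$ is at least the number of special intervals. By $\condP$, each interval is special with a fixed positive probability. The claim follows from \eqref{eq:Theta}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Choose $q\le\frac1{20}$ satisfying \eqref{eq:q}. Let $U^*(t)$, $\mu^*(t)$ and $t^*$ be given by Theorems~\ref{thm:weak}, \ref{thm:low} and \ref{thm:strong} respectively. Under $\condI$, property $\GC$ holds with constants independent of $U$ and $\mu$. Theorem~\ref{thm:criterion} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:mean}}

Taking adjoints if necessary, we may assume $x<y$. Apply Theorem~\ref{thm:main} with $L=y-x-1$ to the pairs
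\[
(A,A')=(c^*_{x\sigma},\,c_{y\sigma'})\qquad\text{and}\qquad(A,A')=(c^*_{x\uparrow}c^*_{x\downarrow},\,c_{y\downarrow}c_{y\uparrow}).
\]
All these operators have norm $1$. So the expectation is at most $2(\ee^{-L^\zeta}+L^{-p})$ if $L\ge L^*$, and at most $2$ otherwise. The last assertion follows by summation over $y$. \qed

%---------------------------------------------------------------------%
\section{Appendix}\label{sec:appendix}

\subsection{Proof of Theorem~\ref{thm:Wegner}}

Fix $y\in X$ and all potential values other than $V_y$. Let $E(v)$ be the ground state energy when $V_y=v\in\DR$. The function $E$ is concave with slopes in $[0,2]$. So $\nu=-E''$ is a positive measure of mass at most $2$. At $v=V_y$ put
\[
a_y=\frac{E(v+s)-E(v-s)}{2s},\qquad
\xi_y=\frac{2E(v)-E(v+s)-E(v-s)}{s}=\int\Bigl(1-\frac{|v-v'|}{s}\Bigr)_+\nu(dv').
\]
Then $\xi_y\ge0$. Integrating over $v$ against $\rho$ gives $\DE\,\xi_y\le2s\|\rho\|_\infty$. Moreover,
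\[
\BH\mp sn_y\ge E(v\mp s)=E_0\mp sa_y-\tfrac s2\xi_y ,
\]
that is,
\[
\pm(n_y-a_y)\le\tfrac12\xi_y+s^{-1}(\BH-E_0).
\]
By Markov's inequality, $\sum_{y\in X}\xi_y\le\frac1{10}$ with probability at least $1-20\|\rho\|_\infty|X|s$. On this event, summation over $y\in I$ gives the claim. \qed

\subsection{Proof of Lemma~\ref{lem:geometry}}

Let $\Gamma\subset\CK$ be a cluster. It has fewer than $w$ edges and contains an edge of the axis. Hence every unit square with an edge in $\Gamma$ lies in the rectangle of the wall, and all bad edges of that square belong to $\Gamma$.

For $r\in\DZ$, let $\Gamma_r$ be the set of edges of $\Gamma$ with $Z>r$ at exactly one endpoint. Every unit square of $\DZ^2$ contains an even number of edges of $\Gamma_r$. Therefore $\Gamma_r$ is the edge boundary of a finite set $B(\Gamma,r)\subset\DZ^2$. Each row that meets $B(\Gamma,r)$ contains an edge of $\Gamma_r$. So $B(\Gamma,r)$ contains at most $|\Gamma_r|$ points of the axis.

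Let $\chi(m)$ be the number of pairs $(\Gamma,r)$ with $(j_0,m)\in B(\Gamma,r)$. An edge $e\in\Gamma$ belongs to exactly $|\nabla_eZ|$ of the sets $\Gamma_r$. Since the wall is not rough,
\[
\sum_{m=-T+1}^T\chi(m)\le\sum_{\Gamma,r}|\Gamma_r|=\sum_{e\in\CK}|\nabla_eZ|<\frac T4 .
\]

Let $(j_0,m)$ and $(j_0,m')$ be points of the axis, and suppose that $Z>r$ at exactly one of them. Then the segment joining them contains an odd number of edges of $\bigcup_\Gamma\Gamma_r$. So, for some $\Gamma$, exactly one of the two points lies in $B(\Gamma,r)$. Summing over $r$ gives
\[
|Z(j_0,m)-Z(j_0,m')|\le\chi(m)+\chi(m').
\]
Averaging over $1\le m\le T$ and $-T+1\le m'\le0$ proves the lemma. \qed

%---------------------------------------------------------------------%
\begin{thebibliography}{99}

\bibitem{AG98} M.~Aizenman and G.~M.~Graf, \emph{Localization bounds for an electron gas}, J. Phys. A \textbf{31} (1998), 6783--6806.

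\bibitem{AW09} M.~Aizenman and S.~Warzel, \emph{Localization bounds for multiparticle systems}, Comm. Math. Phys. \textbf{290} (2009), 903--934.

\bibitem{AW15} M.~Aizenman and S.~Warzel, \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}, Grad. Stud. Math. 168, Amer. Math. Soc., 2015.

\bibitem{AWe90} M.~Aizenman and J.~Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. \textbf{130} (1990), 489--528.

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 3rd ed., Wiley, 2008.

\bibitem{AKPR04} E.~Altman, Y.~Kafri, A.~Polkovnikov and G.~Refael, \emph{Phase transition in a system of one-dimensional bosons with strong disorder}, Phys. Rev. Lett. \textbf{93} (2004), 150402.

\bibitem{BDDF22} S.~Bachmann, W.~De Roeck, B.~Donvil and M.~Fraas, \emph{Stability of invertible, frustration-free ground states against large perturbations}, Quantum \textbf{6} (2022), 793.

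\bibitem{BL82} R.~N.~Bhatt and P.~A.~Lee, \emph{Scaling studies of highly disordered spin-$\frac12$ antiferromagnetic systems}, Phys. Rev. Lett. \textbf{48} (1982), 344--347.

\bibitem{CS09} V.~Chulaevsky and Y.~Suhov, \emph{Multi-particle Anderson localisation: induction on the number of particles}, Math. Phys. Anal. Geom. \textbf{12} (2009), 117--139.

\bibitem{D87} E.~B.~Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. \textbf{109} (1987), 319--333.

\bibitem{DGHP24} W.~De Roeck, L.~Giacomin, F.~Huveneers and O.~Pro\'sniak, \emph{Absence of normal heat conduction in an interacting disordered quantum chain}, arXiv:2408.04338.

\bibitem{DHO20} W.~De Roeck, F.~Huveneers and S.~Olla, \emph{Subdiffusion in one-dimensional Hamiltonian chains with sparse interactions}, J. Stat. Phys. \textbf{180} (2020), 678--698.

\bibitem{E12} T.~Ekanga, \emph{Localization in the multi-particle tight-binding Anderson model at low energy}, arXiv preprint (2012).

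\bibitem{EK24} A.~Elgart and A.~Klein, \emph{Localization in the random XXZ quantum spin chain}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{FW15} M.~Fauser and S.~Warzel, \emph{Multiparticle localization for disordered systems on continuous space via the fractional moment method}, Rev. Math. Phys. \textbf{27} (2015), 1550010.

\bibitem{GS88} T.~Giamarchi and H.~J.~Schulz, \emph{Anderson localization and interactions in one-dimensional metals}, Phys. Rev. B \textbf{37} (1988), 325--340.

\bibitem{tH95} D.~F.~B.~ten Haaf, H.~J.~M.~van Bemmel, J.~M.~J.~van Leeuwen, W.~van Saarloos and D.~M.~Ceperley, \emph{Proof for an upper bound in fixed-node Monte Carlo for lattice fermions}, Phys. Rev. B \textbf{51} (1995), 13039--13045.

\bibitem{HTW22} J.~Henheik, S.~Teufel and T.~Wessel, \emph{Local stability of ground states in locally gapped and weakly interacting quantum spin systems}, Lett. Math. Phys. \textbf{112} (2022), 9.

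\bibitem{I16} J.~Z.~Imbrie, \emph{On many-body localization for quantum spin chains}, J. Stat. Phys. \textbf{163} (2016), 998--1048.

\bibitem{KS80} H.~Kunz and B.~Souillard, \emph{Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires}, Comm. Math. Phys. \textbf{78} (1980), 201--246.

\bibitem{M17} V.~Mastropietro, \emph{Localization in interacting fermionic chains with quasi-random disorder}, Comm. Math. Phys. \textbf{351} (2017), 283--309.

\bibitem{MS21} R.~Matos and J.~Schenker, \emph{Localization and IDS regularity in the disordered Hubbard model within Hartree--Fock theory}, Comm. Math. Phys. \textbf{382} (2021), 1725--1768.

\bibitem{SW16} R.~Seiringer and S.~Warzel, \emph{Decay of correlations and absence of superfluidity in the disordered Tonks--Girardeau gas}, New J. Phys. \textbf{18} (2016), 035002.

\end{thebibliography}

\end{document}
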